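\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[Partial Regularity for the Navier--Stokes--Fourier System]{Partial Regularity of Weak Solutions to the Navier--Stokes--Fourier System with Temperature Dependent Viscosity in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Caffarelli--Kohn--Nirenberg theorem to incompressible heat conducting fluids in three dimensions. The viscosity and the heat conductivity are continuous functions of the temperature lying between two positive constants, and the viscosity has a limit at infinite temperature. For every weak solution obeying the total energy balance and the entropy inequality, the velocity and the temperature are H\"older continuous off a closed set of one dimensional parabolic Hausdorff measure zero. The temperature equation has no defect measure off this set. The velocity is estimated by the local energy inequality, and the entropy inequality shows that the viscosity is almost constant on all but a bounded number of scales. We also prove that a singularity of Type I rescales to a singular solution of the isothermal Navier--Stokes equations, and obtain the Ladyzhenskaya--Prodi--Serrin criteria, including the endpoint $L^\infty_tL^3_x$.
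\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec1}

An incompressible fluid that conducts heat, and is heated by its own internal friction, is governed by the Navier--Stokes--Fourier system
\begin{eqnarray}
&&u_t+(u\cdot\nabla)u+\nabla p=\dv S,\qquad \dv u=0,\label{1.1}\\
&&\theta_t+\dv(\theta u)=\dv(\kappa(\theta)\nabla\theta)+S:\nabla u.\label{1.2}
\end{eqnarray}
Here $x\in\mathbb R^3$, and the unknowns are the velocity $u$, the pressure $p$ and the temperature $\theta>0$. The heat conductivity is $\kappa(\theta)$, and the viscous stress is
$$
S=\mu(\theta)(\nabla u+\nabla u^T).
$$
For smooth solutions of (\ref{1.1}), equation (\ref{1.2}) is equivalent to the balance of the total energy
\begin{equation}\label{1.3}
\partial_t\Big(\frac{|u|^2}{2}+\theta\Big)+\dv\Big[\Big(\frac{|u|^2}{2}+\theta+p\Big)u-Su-\kappa(\theta)\nabla\theta\Big]=0,
\end{equation}
and also to the case of equality in the entropy inequality
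\begin{equation}\label{1.4}
\partial_t\log\theta+\dv\big(u\log\theta-\kappa(\theta)\nabla\log\theta\big)\geq\frac{S:\nabla u}{\theta}+\kappa(\theta)|\nabla\log\theta|^2.
\end{equation}

The source $S:\nabla u$ is only integrable, and it is not known whether (\ref{1.2}) survives the limits used to construct weak solutions, see Lions \cite{Lions}. Naumann \cite{Naumann} obtained solutions with a defect measure in this equation. Feireisl-M\'alek \cite{FM} and Bul\'\i\v cek-Feireisl-M\'alek \cite{BFM} used (\ref{1.3}) instead, and proved global existence for large data with periodic and slip boundary conditions, respectively.

If $\mu$ is constant, then (\ref{1.1}) decouples from the temperature. After the work of Scheffer \cite{Scheffer}, Caffarelli-Kohn-Nirenberg \cite{CKN} proved that the singular set of a suitable weak solution then has one dimensional parabolic Hausdorff measure zero. Shorter proofs were given by Lin \cite{Lin} and Ladyzhenskaya-Seregin \cite{LS}, and Escauriaza-Seregin-\v Sver\'ak \cite{ESS} proved regularity in $L^\infty_tL^3_x$. Much less is known when $\mu$ depends on $\theta$. The closest results known to us are those of Shilkin \cite{Shilkin} on partial regularity of steady flows, of Bul\'\i\v cek-Kaplick\'y-M\'alek \cite{BKM} on the system without convection, and of Bul\'\i\v cek-M\'alek-Shilkin \cite{BMS} on planar flows. To our knowledge, neither the theorem of \cite{CKN} nor that of \cite{ESS} has been extended to (\ref{1.1})--(\ref{1.2}).

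The obstacle is that $\mu(\theta)$ is a priori only a bounded measurable function, and parabolic systems with such coefficients have no H\"older theory. Moreover, the condition of \cite{CKN} does not control the temperature. It says that $r^{-1}\iint|\nabla u|^2$ is small on a parabolic cylinder of radius $r$, whereas the rise in temperature caused by friction on that cylinder is of the order $r^{-3}\iint|\nabla u|^2$. Treating the temperature as a perturbation would thus cost two dimensions in the size of the singular set.

Li-Xin \cite{LX} met the same lack of continuity of $\mu(\theta)$ in the non-isothermal nematic liquid crystal system in two dimensions. Their idea was to give up higher order energies and to recover the missing estimates from local energy inequalities, which involve only the upper and lower bounds of $\mu$. Their solutions also satisfy entropy inequalities for concave functions of $\theta$. We use these two kinds of inequalities in three dimensions, one scale at a time. The first controls the velocity however rough the viscosity is, and the second limits the number of scales on which it can be rough.

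We fix some notation. For $z=(x,t)$, let $Q_r(z)=B_r(x)\times(t-r^2,t)$. The centre is omitted when it is the origin or is clear from the context. The mean of $f$ over $Q_r$ is $(f)_r$, and its mean over $B_r$ at a fixed time is $[f]_r$. H\"older continuity and the one dimensional Hausdorff measure $\mathcal P^1$ refer to the distance $d((x,t),(y,s))=|x-y|+|t-s|^{1/2}$. We set
\begin{align*}
&A(r)=\esssup_{-r^2<t<0}\frac1r\int_{B_r}|u|^2dx,&&E(r)=\frac1r\int_{Q_r}|\nabla u|^2dxdt,\\
&U(r)=\frac1{r^2}\int_{Q_r}|u|^3dxdt,&&P(r)=\frac1{r^2}\int_{Q_r}|p|^{\frac32}dxdt,
\end{align*}
and $\Psi=U+P$. We write $E(z,r)$, $U(z,r)$, etc.\ when the centre is $z$.

\begin{definition}\label{def1.1}
Let $\cO\subseteq\mathbb R^3\times\mathbb R$ be open. A triple $(u,p,\theta)$ is a weak solution in $\cO$ if

(i) $\theta>0$ a.e., and on every cylinder compactly contained in $\cO$,
\begin{eqnarray*}
&&u\in L^\infty_tL^2_x\cap L^2_tH^1_x,\qquad p\in L^{\frac32},\qquad\log\theta\in L^2_tH^1_x,\\
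&&\theta,\ \nabla\theta,\ \theta u,\ \theta^{-1}S:\nabla u\in L^1;
\end{eqnarray*}

(ii) (\ref{1.1}), (\ref{1.3}) and (\ref{1.4}) hold in $\mathcal D'(\cO)$.

A point of $\cO$ is regular if $u$ and $\theta$ are H\"older continuous in a neighbourhood of it. The other points are singular, and they form a relatively closed set $\Sigma$.
\end{definition}

Our standing assumption is that $\mu$ and $\kappa$ are continuous on $[0,\infty)$ and that, for some $\Lambda\geq1$,
\begin{equation}\label{1.5}
\Lambda^{-1}\leq\mu,\kappa\leq\Lambda,\qquad\mu(\infty):=\lim_{\theta\rightarrow\infty}\mu(\theta)\ \mbox{ exists}.
\end{equation}

The main result is the following.

\begin{theorem}\label{thm1.1}
Assume (\ref{1.5}), and let $(u,p,\theta)$ be a weak solution in $\cO$. Then
$$
\mathcal P^1(\Sigma)=0,
$$
and (\ref{1.2}) holds in $\mathcal D'(\cO\setminus\Sigma)$.

Moreover, there are $\varepsilon_0,\varepsilon_*>0$, depending only on $\Lambda$ and the function $\mu$, such that $z_0\in\cO$ is regular under either of the following conditions:

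(i) $\Psi(z_0,r)<\varepsilon_0$ for one $r>0$ with $\overline{Q_r(z_0)}\subseteq\cO$;

(ii) $\limsup_{r\rightarrow0}E(z_0,r)<\varepsilon_*$.
\end{theorem}

The second theorem says that heating cannot produce a new kind of Type I singularity.

\begin{theorem}\label{thm1.2}
Assume (\ref{1.5}), let $(u,p,\theta)$ be a weak solution in $\cO$, and let $z_0=(x_0,t_0)\in\cO$.

(i) Suppose that $z_0\in\Sigma$ and $\limsup_{r\rightarrow0}U(z_0,r)<\infty$. Set
$$
\theta_*=\lim_{r\rightarrow0}\essinf_{Q_r(z_0)}\theta\in[0,\infty].
$$
Then every sequence $r_k\rightarrow0$ has a subsequence along which
$$
u_k(x,t)=r_ku(x_0+r_kx,t_0+r_k^2t)
$$
converges in $L^3(Q_R)$ for all $R>0$. The limit is a suitable weak solution, in the local sense of \cite{Lin}, of the Navier--Stokes equations with the constant viscosity $\mu(\theta_*)$. It is unbounded in every $Q_R$.

(ii) If $u\in L^s_tL^q_x(Q_r(z_0))$ for some $r>0$, where $\frac2s+\frac3q=1$ and $3\leq q\leq\infty$, then $z_0$ is regular.
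\end{theorem}

Solutions to which these theorems apply exist for arbitrarily large data.

\begin{theorem}\label{thm1.3}
Assume (\ref{1.5}). Let $u_0\in L^2(\mathbb T^3)$ be divergence free, and let $\theta_0\in L^1(\mathbb T^3)$ satisfy $\theta_0\geq\underline\theta$ for a constant $\underline\theta>0$. Then there is a spatially periodic weak solution in $\mathbb R^3\times(0,\infty)$ with $\theta\geq\underline\theta$, for which (\ref{1.1}) and (\ref{1.3}) hold weakly with the initial values $u_0$ and $\frac12|u_0|^2+\theta_0$. It is regular off a closed set of $\mathcal P^1$ measure zero.
\end{theorem}

\begin{remark}
(i) No smallness of the variation of $\mu$, and no bound on $\mu'$, is required. Any monotone viscosity with the bounds in (\ref{1.5}) is allowed, for instance the Arrhenius law $\mu_0e^{\alpha/\theta}$ on $\theta\geq\underline\theta$.

(ii) The regularity criteria contain no condition on the temperature. For constant $\mu$, the bound on the singular set is that of \cite{CKN}.

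(iii) By Proposition \ref{prop3.1}, the defect in (\ref{1.2}) is a nonnegative measure, equal to the kinetic energy lost in excess of $S:\nabla u$. Theorem \ref{thm1.1} confines this measure to $\Sigma$.
\end{remark}

\begin{remark}
The existence statement in Theorem \ref{thm1.3} is essentially that of \cite{FM}. We include a proof because (\ref{1.4}) is needed. Our results concern interior points. They do not cover viscosities that degenerate, are unbounded, or have no limit at infinity.
\end{remark}

The proof of Theorem \ref{thm1.1} runs as follows. By (\ref{1.4}), the bounded function $w=\theta/(1+\theta)$ is a supersolution of a drift diffusion equation, and by (\ref{1.5}) the viscosity is a uniformly continuous function of $w$. The infimum of $w$ over $Q_r$ does not decrease as $r$ decreases. We show that it rises by a definite amount at each scale on which $w$ is not almost constant, provided that $U(r)$ is bounded. Since $0\leq w\leq1$, the number of such scales is bounded, although their position is unknown. At these scales the oscillation of $u$ grows at most by a fixed factor. At all other scales the local energy inequality allows a comparison with the Stokes system with constant viscosity, and the oscillation decays. The temperature is treated only after the velocity is known to be H\"older continuous.

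Several tools come from earlier work. The comparison with the Stokes system follows \cite{Lin,LS}. The growth lemma is proved by the methods of De Giorgi and Moser, which were adapted to divergence free drifts by Nazarov-Ural'tseva \cite{NU}. Using the monotone infima of a supersolution to find scales of small oscillation is a classical device for diagonal systems with quadratic growth, see Struwe \cite{Struwe} and Caffarelli \cite{Caffarelli}. For the persistence of singularities under rescaling when $\mu$ is constant, see Albritton-Barker \cite{AB}.

Section \ref{sec2} collects the linear tools. Section \ref{sec3} derives the local energy inequality, and Section \ref{sec4} counts the scales on which the viscosity oscillates. The local regularity result is proved in Section \ref{sec5}, Theorems \ref{thm1.1} and \ref{thm1.2} in Section \ref{sec6}, and Theorem \ref{thm1.3} in Section \ref{sec7}.

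\section{Preliminaries}\label{sec2}

Unless stated otherwise, constants depend only on $\Lambda$ and the function $\mu$. We shall use the standard embedding
\begin{equation}\label{2.1}
\|f\|_{L^{10/3}(Q_1)}^2+\|f\|_{L^4_tL^3_x(Q_1)}^2\leq C\big(\|f\|_{L^\infty_tL^2_x(Q_1)}^2+\|\nabla f\|_{L^2(Q_1)}^2\big)
\end{equation}
and the following compactness lemma.

\begin{lemma}\label{lem2.1}
(See Simon \cite{Simon}, Corollary 4) Let $X\subseteq B\subseteq Y$ be Banach spaces with the first embedding compact, and let $1\leq q<\infty$. A bounded sequence in $L^q(0,T;X)$ whose time derivatives are bounded in $L^1(0,T;Y)$ is relatively compact in $L^q(0,T;B)$.
\end{lemma}

The next lemma is the usual splitting of the pressure.

\begin{lemma}\label{lem2.2}
If $p,F\in L^{3/2}(B_r)$ and $\Delta p=\dv\dv F$ in $B_r$, then for $0<s\leq r$,
\begin{align}
\int_{B_s}|p|^{\frac32}&\leq C\Big(\frac sr\Big)^3\int_{B_r}|p|^{\frac32}+C\int_{B_r}|F|^{\frac32},\label{2.2}\\
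\int_{B_s}|p-[p]_s|^{\frac32}&\leq C\Big(\frac sr\Big)^{\frac92}\int_{B_r}|p|^{\frac32}+C\int_{B_r}|F|^{\frac32}.\label{2.3}
\end{align}
\end{lemma}

\begin{proof}
We may assume $s\leq r/2$. By the Calder\'on--Zygmund theorem, $p_1=\Delta^{-1}\dv\dv(F1_{B_r})$ satisfies $\|p_1\|_{3/2}\leq C\|F\|_{L^{3/2}(B_r)}$. The function $p-p_1$ is harmonic in $B_r$, and the interior bounds for it and its gradient give the two estimates.
\end{proof}

For a vector field $u\in L^2$ and a measurable function $a$ with $\Lambda^{-1}\leq a\leq\Lambda$, we write
$$
\cL f=f_t+u\cdot\nabla f-\dv(a\nabla f).
$$

\begin{lemma}\label{lem2.3}
Let $s\in L^2_tH^1_x$ and $f\in L^1$ satisfy $\cL s\geq f$ in a cylinder. Let $g$ be nondecreasing, $C^1$ and piecewise $C^2$ on an interval containing the values of $s$, with $g'$ and $g''$ bounded. Then, in the sense of distributions,
$$
\cL g(s)\geq g'(s)f-g''(s)a|\nabla s|^2.
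$$
\end{lemma}

\begin{proof}
Assume first that $g\in C^2$, and let a subscript $h$ denote mollification in space and time. We have
$$
\partial_ts_h+(u\cdot\nabla s)_h-\dv(a\nabla s)_h\geq f_h.
$$
Multiply by $g'(s_h)\phi$, where $\phi\geq0$ is a test function, and integrate by parts. Along a subsequence, $g'(s_h)$ and $g''(s_h)$ converge boundedly a.e. Also $(u\cdot\nabla s)_h$ and $f_h$ converge in $L^1_{\rm loc}$, while $\nabla s_h$ and $(a\nabla s)_h$ converge in $L^2_{\rm loc}$. Hence every term passes to the limit. The piecewise $C^2$ case follows by mollifying $g$, since $\nabla s=0$ a.e.\ on each level set of $s$.
\end{proof}

When the drift is bounded we have the De Giorgi--Nash--Moser theory.

\begin{lemma}\label{lem2.4}
(See Aronson \cite{Aronson}) Let $u$ be bounded on a strip $\mathbb R^3\times(t_0,t_1)$. There is $\gamma\in(0,1)$ for which the following hold, with constants depending also on the bound of $u$ and on the sets involved.

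(i) A solution $H\in L^2_tH^1_x$ of $\cL H=0$ in a cylinder is $C^\gamma$ on compact subsets, with norm at most $C\|H\|_{L^1}$.

(ii) $\cL$ has a fundamental solution $\Gamma(z,\zeta)\geq0$ with Gaussian upper bounds. In particular $\int\Gamma(z,\zeta)dz\leq C$ and, for $z,z'$ in a compact subset of the strip,
$$
\Gamma(z,\zeta)\leq\frac{C}{d(z,\zeta)^3},\qquad|\Gamma(z,\zeta)-\Gamma(z',\zeta)|\leq\frac{Cd(z,z')^\gamma}{d(z,\zeta)^{3+\gamma}},
$$
the latter when $d(z,\zeta)\geq4d(z,z')$.

(iii) For a test function $\xi$, the function $\psi=\int\Gamma(z,\cdot)\xi(z)dz$ is continuous, vanishes near $t=t_1$, and solves the adjoint equation $\cL^*\psi=\xi$. Moreover $\psi\in L^2_tH^1_x$ and $\psi_t\in L^2_tH^{-1}_x$.
\end{lemma}

The last lemma is needed only for the case $q=3$ of Theorem \ref{thm1.2}.

\begin{lemma}\label{lem2.5}
(See Escauriaza-Seregin-\v Sver\'ak \cite{ESS}, Theorem 1.4) Let $v\in L^\infty_tL^3_x\cap L^2_tH^1_x(Q_1)$ solve the Navier--Stokes equations with constant viscosity in $Q_1$, with a pressure in $L^{3/2}(Q_1)$. Then $v$ is bounded in $Q_r$ for some $r>0$.
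\end{lemma}

\section{The local energy inequality}\label{sec3}

In this section we extract from Definition \ref{def1.1} the two inequalities on which the proof rests. Set
$$
h_k(\theta)=\frac{k\theta}{k+\theta},\qquad k=1,2,\dots
$$

\begin{proposition}\label{prop3.1}
Let $(u,p,\theta)$ be a weak solution in $\cO$, and take $a=\kappa(\theta)$ in $\cL$. Then $h_k(\theta)$ is locally in $L^2_tH^1_x$, and
$$
\sigma_k:=\cL h_k(\theta),\qquad\sigma:=\theta_t+\dv(\theta u-\kappa(\theta)\nabla\theta)
$$
are nonnegative Radon measures. Moreover, $\sigma_k\rightarrow\sigma$ against continuous functions of compact support, $\sigma\geq S:\nabla u$, and
\begin{equation}\label{3.1}
\partial_t\frac{|u|^2}{2}+\dv\Big[\Big(\frac{|u|^2}{2}+p\Big)u-Su\Big]=-\sigma.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem2.3} to (\ref{1.4}), with $s=\log\theta$ and $g(s)=h_k(e^s)$. Both $g'$ and $g''$ are bounded, and
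$$
g'(s)=\theta h_k'(\theta),\qquad g'(s)-g''(s)=-\theta^2h_k''(\theta)\geq0.
$$
Therefore $\sigma_k\geq h_k'(\theta)S:\nabla u\geq0$. As $k\rightarrow\infty$, we have $h_k(\theta)\uparrow\theta$ and $h_k'(\theta)\uparrow1$. Since $\theta$, $\theta u$ and $\nabla\theta$ are locally integrable, $\sigma_k\rightarrow\sigma$ in distributions and $\sigma\geq S:\nabla u$. Nonnegative distributions are measures, and their convergence as distributions implies convergence as measures. Finally, (\ref{3.1}) is (\ref{1.3}) minus the identity defining $\sigma$.
\end{proof}

Define $\tilde\mu(w)=\mu(\frac{w}{1-w})$ for $0\leq w<1$, and $\tilde\mu(1)=\mu(\infty)$. By (\ref{1.5}), $\tilde\mu$ is continuous on $[0,1]$. This is the only use of the limit at infinity.

We call $(u,p,w)$ \emph{admissible} in $Q_r$ if
$$
u\in L^\infty_tL^2_x\cap L^2_tH^1_x,\qquad p\in L^{\frac32},\qquad w\in L^2_tH^1_x,\qquad0\leq w\leq1
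$$
in $Q_r$, if (\ref{1.1}) holds with $S=\tilde\mu(w)(\nabla u+\nabla u^T)$, and if
\begin{eqnarray}
&&\partial_t\frac{|u|^2}{2}+\dv\Big[\Big(\frac{|u|^2}{2}+p\Big)u-Su\Big]\leq-S:\nabla u,\label{3.2}\\
&&\cL w\geq0\quad\mbox{for some measurable $a$ with }\Lambda^{-1}\leq a\leq\Lambda.\label{3.3}
\end{eqnarray}
By Proposition \ref{prop3.1}, a weak solution gives an admissible triple, with $w=h_1(\theta)$, in every cylinder compactly contained in $\cO$. Only the sign of the heat source is kept in (\ref{3.3}). For this reason admissibility is preserved by the scaling
\begin{equation}\label{3.4}
(u,p,w)(x,t)\longmapsto(ru,r^2p,w)(rx,r^2t),
\end{equation}
although the system (\ref{1.1})--(\ref{1.2}) is not. The quantities $A,E,U,P$ are invariant under (\ref{3.4}).

\begin{lemma}\label{lem3.1}
Let $(u,p,w)$ be admissible in $Q_1$. Let $b\in\mathbb R^3$, $c\in L^{3/2}(-1,0)$ and $v=u-b$. Then
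\begin{align*}
\esssup_{-\frac14<t<0}\int_{B_{1/2}}|v|^2dx&+\int_{Q_{1/2}}|\nabla v|^2dxdt\\
&\leq C\int_{Q_1}\big(|v|^2+|u||v|^2+|p-c(t)||v|\big)dxdt.
\end{align*}
\end{lemma}

\begin{proof}
Subtracting the scalar product of (\ref{1.1}) with $b$ from (\ref{3.2}), and using $\dv u=0$, gives
$$
\partial_t\frac{|v|^2}{2}+\dv\Big[\frac{|v|^2}{2}u+(p-c)v-Sv\Big]\leq-\frac{1}{2\Lambda}|\nabla v+\nabla v^T|^2.
$$
Test with $\phi^2$ up to an arbitrary time, where $\phi=1$ on $Q_{1/2}$ and $\phi=0$ near the parabolic boundary of $Q_1$. The stress term is absorbed by means of
$$
2|\phi Sv\cdot\nabla\phi|\leq\frac1{4\Lambda}|\nabla v+\nabla v^T|^2\phi^2+C|v|^2|\nabla\phi|^2.
$$
To recover the full gradient, apply $2\int|\nabla f|^2\leq\int|\nabla f+\nabla f^T|^2$ to the compactly supported field $f=\phi v$.
\end{proof}

\section{The oscillation of the viscosity}\label{sec4}

For an admissible triple, set
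$$
m(r)=\essinf_{Q_r}w\in[0,1],
$$
which is a nonincreasing function of $r$. Given $\delta\in(0,\frac14)$, we call the scale $r$ \emph{$\delta$-good} if
\begin{equation}\label{4.1}
\big|\{w\geq m(r)+\delta\}\cap Q_{r/2}\big|<\delta r^5,
\end{equation}
and \emph{$\delta$-bad} otherwise. At a good scale the viscosity is close to the constant $\tilde\mu(m(r))$ on most of $Q_{r/2}$. The aim of this section is to show that bad scales are rare.

\begin{proposition}\label{prop4.1}
Let $(u,p,w)$ be admissible in $Q_1$, and let $\delta\in(0,\frac14)$, $\rho\in(0,1)$ and $M>0$.

(i) There is $N=N(\delta,\rho,M,\Lambda)$ such that at most $N$ of the scales $r=\rho^j$, $j\geq0$, are $\delta$-bad and satisfy $U(r)\leq M$.

(ii) If $U(r)\leq M$ for all small $r$, then all sufficiently small scales are $\delta$-good.
\end{proposition}

The proof depends on a growth lemma. The drift is assumed to be bounded in $L^3$ at one scale only.

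\begin{lemma}\label{lem4.1}
Let $\dv u=0$ and $\int_{Q_1}|u|^3\leq M$. Let $v\in L^2_tH^1_x(Q_1)$ satisfy $0\leq v\leq1$ and $\cL v\geq0$. If $\delta\in(0,\frac14)$ and
$$
\big|\{v\geq\delta\}\cap Q_{1/2}\big|\geq\delta,
$$
then $v\geq c_0$ a.e.\ in $Q_{r_\delta}$, where $r_\delta=\sqrt{\delta/8}$ and $c_0=c_0(\delta,M,\Lambda)>0$.
\end{lemma}

\begin{proof}
In this proof, constants depend on $\delta$, $M$ and $\Lambda$. For $\eta\in(0,\frac12)$, to be chosen at the end, set
$$
g=\log\frac{1+\eta}{v+\eta},\qquad\ell=\log\frac{1+\eta}{\eta}\geq1.
$$
Then $0\leq g\leq\ell$, and Lemma \ref{lem2.3} gives $\cL g\leq-a|\nabla g|^2$.

\textbf{Step 1. The mean of $g$ is much smaller than $\ell$.} For $\phi\in C_0^\infty(B_1)$, testing with $\phi^2$ and using Young's inequality gives, in $\mathcal D'(-1,0)$,
\begin{equation}\label{4.2}
\frac{d}{dt}\int g\phi^2dx+\frac1{2\Lambda}\int|\nabla g|^2\phi^2dx\leq C\int\big(|\nabla\phi|^2+|u|^2\phi^2\big)dx.
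\end{equation}
Taking $\phi=1$ on $B_{3/4}$, we find
$$
\int_{-1}^0\int_{B_{3/4}}|\nabla g|^2dxdt\leq C\ell.
$$
Next take $\phi$ supported in $B_{3/4}$ with $\int\phi^2=1$, and set $G(t)=\int g\phi^2dx$. By (\ref{4.2}) and Poincar\'e's inequality,
\begin{equation}\label{4.3}
G(t)\leq G(s)+C\ \mbox{ for a.e. }s<t,\qquad\int_{-1}^0\int_{B_{3/4}}|g-G|dxdt\leq C\sqrt\ell.
\end{equation}
Since $|B_{1/2}|<1$, the set $Z=\{v\geq\delta\}\cap Q_{1/2}\cap\{t<-\delta/2\}$ has measure at least $\delta/2$. On $Z$ we have $g\leq\log(2/\delta)$, so the mean of $G$ over $Z$ is at most $C\sqrt\ell$. The first inequality in (\ref{4.3}) then gives $G(t)\leq C\sqrt\ell$ for a.e.\ $t>-\delta/2$. With $R=\sqrt{\delta/2}$ and $f=g/\ell$, we conclude that
\begin{equation}\label{4.4}
0\leq f\leq1,\qquad\cL f\leq0,\qquad\int_{Q_R}f\,dxdt\leq C\ell^{-\frac12}.
\end{equation}

\textbf{Step 2. A pointwise bound.} For $i\geq0$, let
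$$
k_i=\tfrac12-2^{-i-2},\quad R_i=\tfrac12(1+2^{-i})R,\quad Z_i=\{f>k_i\}\cap Q_{R_i},\quad y_i=|Z_i|.
$$
Choose $0\leq\zeta_i\leq1$, equal to $1$ on $Q_{R_{i+1}}$ and vanishing near the parabolic boundary of $Q_{R_i}$, with $|\partial_t\zeta_i|+|\nabla\zeta_i|^2\leq C4^i$. By Lemma \ref{lem2.3},
$$
\cL\big(\tfrac12(f-k_i)_+^2\big)\leq-a|\nabla(f-k_i)_+|^2.
$$
Test this with $\zeta_i^2$. Since $\dv u=0$, the derivative in the drift term can be moved onto $\zeta_i^2$. Hence $f_i=\zeta_i(f-k_i)_+$ satisfies
$$
\|f_i\|_{L^\infty_tL^2_x}^2+\|\nabla f_i\|_{L^2}^2\leq C4^i\int_{Z_i}(1+|u|)dxdt\leq C4^iy_i^{\frac23}.
$$
As $f_i\geq2^{-i-3}$ on $Z_{i+1}$, the embedding (\ref{2.1}) yields $y_{i+1}^{3/5}\leq C16^iy_i^{2/3}$. Thus
$$
y_{i+1}\leq C2^{7i}y_i^{\frac{10}{9}}.
$$
The exponent exceeds $1$, so $y_i\rightarrow0$ if $y_0$ is below a constant independent of $\eta$. By (\ref{4.4}), $y_0\leq C\ell^{-1/2}$, and we can fix $\eta=\eta(\delta,M,\Lambda)$ so that this is the case. Then $f\leq\frac12$ in $Q_{R/2}=Q_{r_\delta}$, which means that $v\geq\sqrt{\eta(1+\eta)}-\eta>0$ there.
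\end{proof}

\textbf{Proof of Proposition \ref{prop4.1}.} Let $r$ be $\delta$-bad with $U(r)\leq M$. After the scaling (\ref{3.4}), Lemma \ref{lem4.1} applies to $v=w-m(r)$ and gives
\begin{equation}\label{4.5}
m(r_\delta r)\geq m(r)+c_0.
\end{equation}
Choose an integer $L$ with $\rho^L\leq r_\delta$. Each index $j$ counted in (i) satisfies $m(\rho^{j+L})\geq m(\rho^j)+c_0$. Since $m$ is monotone with values in $[0,1]$, each residue class modulo $L$ contains at most $1/c_0$ such indices. This proves (i) with $N=\lceil L/c_0\rceil$. Since $m(r)$ has a limit as $r\rightarrow0$, (\ref{4.5}) fails for all small $r$, which proves (ii). \qed

\section{The local regularity}\label{sec5}

This section is devoted to the following result.

\begin{proposition}\label{prop5.1}
There is $\varepsilon_0>0$ with the following property. Let $(u,p,\theta)$ be a weak solution in $\cO$, let $\overline{Q_r(z_0)}\subseteq\cO$, and suppose that $\Psi(z_0,r)\leq\varepsilon_0$. Then, in $Q_{r/2}(z_0)$, we have $|u|\leq C/r$, the functions $u$ and $\theta$ are locally H\"older continuous, and (\ref{1.2}) holds.
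\end{proposition}

We measure the oscillation and the mean of the velocity by the scale invariant quantities
\begin{eqnarray*}
&&Y(r)=\Big(\frac1{r^2}\int_{Q_r}|u-(u)_r|^3\Big)^{\frac13}+\Big(\frac1{r^2}\int_{Q_r}|p-[p]_r|^{\frac32}\Big)^{\frac23},\\
&&\beta(r)=r|(u)_r|.
\end{eqnarray*}
Note that $U^{1/3}\leq Y+2\beta$. The first lemma gives decay at a good scale.

\begin{lemma}\label{lem5.1}
There are $\rho,\delta\in(0,\frac14)$ with the following property. If $(u,p,w)$ is admissible in $Q_r$, the scale $r$ is $\delta$-good, and $Y(r)+2\beta(r)\leq\delta$, then
$$
Y(\rho r)\leq\rho^{\frac32}Y(r).
$$
\end{lemma}

\begin{proof}
We may take $r=1$. Fix $\rho\in(0,\frac14)$, to be specified below, and suppose that no $\delta$ works. Then there are admissible triples $(u_k,p_k,w_k)$ which satisfy the hypotheses with $\delta_k\rightarrow0$ and violate the conclusion. Let $Y_k$ be the value of $Y(1)$ for the $k$-th triple. It is positive, since otherwise $Y(\rho)$ would vanish as well. Set
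$$
v_k=\frac{u_k-(u_k)_1}{Y_k},\qquad q_k=\frac{p_k-[p_k]_1}{Y_k}.
$$
Then $\|v_k\|_{L^3(Q_1)}+\|q_k\|_{L^{3/2}(Q_1)}=1$, and $u_k\rightarrow0$ in $L^3(Q_1)$. By Lemma \ref{lem3.1}, $v_k$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x(Q_{1/2})$.

Along a subsequence the essential infima of $w_k$ over $Q_1$ converge. By (\ref{4.1}), $w_k$ converges in measure on $Q_{1/2}$ to the same constant. Hence $\tilde\mu(w_k)\rightarrow\bar\mu$ in $L^6(Q_{1/2})$ for a constant $\bar\mu\in[\Lambda^{-1},\Lambda]$. We write (\ref{1.1}) as
\begin{equation}\label{5.1}
\partial_tv_k-\bar\mu\Delta v_k+\nabla q_k=\dv F_k,\qquad\dv v_k=0,
\end{equation}
where
$$
F_k=(\tilde\mu(w_k)-\bar\mu)(\nabla v_k+\nabla v_k^T)-v_k\otimes u_k\longrightarrow0\quad\mbox{in }L^{\frac32}(Q_{1/2}).
$$
Since $\Delta q_k=\dv\dv F_k$, estimate (\ref{2.3}) gives
\begin{equation}\label{5.2}
\limsup_{k\rightarrow\infty}\Big(\frac1{\rho^2}\int_{Q_\rho}|q_k-[q_k]_\rho|^{\frac32}\Big)^{\frac23}\leq C\rho^{\frac53}.
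\end{equation}

By (\ref{5.1}), Lemma \ref{lem2.1} and (\ref{2.1}), a further subsequence satisfies $v_k\rightarrow v$ in $L^3(Q_{1/2})$ and $q_k\rightharpoonup q$ in $L^{3/2}(Q_{1/2})$. The limits have norm at most $1$, and
$$
v_t-\bar\mu\Delta v+\nabla q=0,\qquad\Delta q=0.
$$
The function $\hat v(x,t)=-\int_{-1/4}^t\nabla q(x,s)ds$ is harmonic in $x$. In $B_{1/3}\times(-\frac14,0)$, the interior estimates for $q$ and H\"older's inequality in time give
$$
|\hat v|+|\nabla\hat v|\leq C,\qquad|\hat v(x,t)-\hat v(x,s)|\leq C|t-s|^{\frac13}.
$$
The difference $v-\hat v$ solves the heat equation there, so it is Lipschitz in $Q_{1/4}$ with constant $C$. Consequently $|v-(v)_\rho|\leq C\rho^{2/3}$ in $Q_\rho$, and
$$
\lim_{k\rightarrow\infty}\Big(\frac1{\rho^2}\int_{Q_\rho}|v_k-(v_k)_\rho|^3\Big)^{\frac13}\leq C\rho^{\frac53}.
$$
Adding (\ref{5.2}) and recalling that the conclusion fails for each $k$, we obtain $\rho^{3/2}\leq C_0\rho^{5/3}$ with $C_0=C_0(\Lambda)$. This is a contradiction if $\rho$ is chosen so that $C_0\rho^{1/6}<1$.
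\end{proof}

From now on $\rho$ and $\delta$ are those of Lemma \ref{lem5.1}. At any scale, good or bad, H\"older's inequality gives a constant $C_1=C_1(\rho)\geq1$ such that
\begin{equation}\label{5.3}
Y(s)\leq C_1Y(r),\qquad\beta(s)\leq\frac sr\beta(r)+C_1Y(r)\qquad\mbox{for }\rho r\leq s\leq r.
\end{equation}

\begin{lemma}\label{lem5.2}
There is $\varepsilon_0>0$ such that, if $(u,p,w)$ is admissible in $Q_1$ and $\Psi(1)\leq\varepsilon_0$, then $\|u\|_{C^{1/2}(Q_{1/2})}\leq C$ and
\begin{equation}\label{5.4}
\int_{Q_s(z)}|\nabla u|^2dxdt\leq Cs^4\qquad\mbox{for }z\in Q_{1/2},\ 0<s\leq\tfrac14.
\end{equation}
\end{lemma}

\begin{proof}
Let $N=N(\delta,\rho,1,\Lambda)$ be given by Proposition \ref{prop4.1}, and set
$$
K=(C_1\rho^{-\frac32})^N,\qquad C_2=1+\frac{C_1K}{\rho(1-\sqrt\rho)},\qquad\varepsilon_1=\frac{\delta}{K+2C_2}.
$$
We claim that any admissible triple with $Y(1)+\beta(1)\leq\varepsilon_1$ satisfies
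\begin{equation}\label{5.5}
Y(\rho^j)\leq K\rho^{\frac{3j}2}\varepsilon_1,\qquad\beta(\rho^j)\leq C_2\rho^j\varepsilon_1,\qquad j\geq0.
\end{equation}
This is clear for $j=0$. Suppose that it holds for all indices $i<j$. For these indices $Y(\rho^i)+2\beta(\rho^i)\leq\delta$, and hence $U(\rho^i)\leq1$. By Proposition \ref{prop4.1}, the number $n$ of $\delta$-bad scales among them is at most $N$. We use Lemma \ref{lem5.1} at the good scales and (\ref{5.3}) at the bad ones, and get
$$
Y(\rho^j)\leq C_1^n\rho^{\frac32(j-n)}Y(1)\leq K\rho^{\frac{3j}2}\varepsilon_1.
$$
The second inequality in (\ref{5.3}) gives
$$
\beta(\rho^j)\leq\rho^j\varepsilon_1+C_1K\varepsilon_1\sum_{i<j}\rho^{j-1-i}\rho^{\frac{3i}2}\leq C_2\rho^j\varepsilon_1.
$$
This proves (\ref{5.5}).

For $z\in Q_{1/2}$ we have $Q_{1/2}(z)\subseteq Q_1$. If $\varepsilon_0$ is small, then $Y(z,\frac12)+\beta(z,\frac12)\leq\varepsilon_1$ for all such $z$. Scaling, (\ref{5.5}) and (\ref{5.3}) yield
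$$
Y(z,s)\leq Cs^{\frac32},\qquad\beta(z,s)\leq Cs,\qquad0<s\leq\tfrac12.
$$
Thus the means of $u$ on $Q_s(z)$ are bounded, and its mean oscillation there is at most $Cs^{1/2}$. Campanato's criterion gives the H\"older bound. Finally, the scaled form of Lemma \ref{lem3.1}, with $b$ and $c$ the means of $u$ and $p$, gives
$$
E(z,s/2)\leq C\big(1+U(z,s)^{\frac13}\big)Y(z,s)^2\leq Cs^3,
$$
which is (\ref{5.4}).
\end{proof}

It remains to treat the temperature. We do not yet know that $\nabla\theta\in L^2$, so Lemma \ref{lem2.4} cannot be applied to $\theta$ directly. We apply it to the truncations $h_k(\theta)$.

\begin{lemma}\label{lem5.3}
Let $(u,p,\theta)$ be a weak solution in an open cylinder $Q$, in which $u$ is bounded. Then (\ref{1.2}) holds in $Q$. If in addition $\int_{Q_s(z)}|\nabla u|^2\leq C's^4$ for some $C'$ and all small cylinders $Q_s(z)\subseteq Q$, then $\theta$ is locally H\"older continuous in $Q$.
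\end{lemma}

\begin{proof}
Mollify (\ref{1.1}) in space and time, and test with the mollified velocity times a test function. Since $u\in L^\infty$, $(u\cdot\nabla)u\in L^2_{\rm loc}$, $S\in L^2_{\rm loc}$ and $p\in L^{3/2}_{\rm loc}$, we can pass to the limit and obtain (\ref{3.2}) with equality. Comparing with (\ref{3.1}) gives $\sigma=S:\nabla u$, which is (\ref{1.2}).

Let $Q'$ be a cylinder compactly contained in $Q$, and take $0\leq\phi\in C_0^\infty(Q)$ with $\phi=1$ on $Q'$. Extend $u$ by $0$ and $a=\kappa(\theta)$ by $1$ to a strip containing $\overline Q$. Writing $\theta_k=h_k(\theta)$, we have $\cL(\phi\theta_k)=\phi\sigma_k+f_k$, where
$$
f_k=\theta_k(\phi_t+u\cdot\nabla\phi)-a\nabla\theta_k\cdot\nabla\phi-\dv(a\theta_k\nabla\phi)
$$
belongs to $L^2_tH^{-1}_x$ and vanishes in $Q'$. Let $H_k\in L^2_tH^1_x$ solve $\cL H_k=f_k$ in the strip with zero initial value. Then $V_k=\phi\theta_k-H_k$ lies in $L^2_tH^1_x$, vanishes near the initial time, and satisfies $\cL V_k=\phi\sigma_k$.

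Let $\xi$ and $\psi$ be as in Lemma \ref{lem2.4} (iii), and test the last equation with mollifications of $\psi$. These converge locally uniformly and in $L^2_tH^1_x$, and their time derivatives converge in $L^2_tH^{-1}_x$. In the limit,
$$
\int V_k\xi\,dxdt=\int\psi\phi\,d\sigma_k.
$$
Since $\|\psi\|_\infty\leq C\|\xi\|_\infty$, the sequence $V_k$ is bounded in $L^1$. By Proposition \ref{prop3.1}, it converges in distributions to
$$
V(z)=\int\Gamma(z,\zeta)\phi(\zeta)\,d\sigma(\zeta).
$$
In $Q'$, the functions $H_k=\theta_k-V_k$ solve $\cL H_k=0$ and are bounded in $L^1$. By Lemma \ref{lem2.4} (i), their limit $\theta-V$ is locally $C^\gamma$ in $Q'$.

By hypothesis, $\phi\sigma$ gives mass at most $Cs^4$ to each parabolic ball of radius $s$. Let $z,z'\in Q'$ and $h=d(z,z')$. Using Lemma \ref{lem2.4} (ii) on dyadic shells, we obtain
$$
|V(z)-V(z')|\leq C\sum_{j\geq0}2^{-j}h+Ch^\gamma\sum_{j\geq0,\ 2^jh\leq C}(2^jh)^{1-\gamma}\leq Ch^\gamma.
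$$
Hence $\theta$ is locally $C^\gamma$ in $Q'$.
\end{proof}

\textbf{Proof of Proposition \ref{prop5.1}.} Apply Lemma \ref{lem5.2} to $(u,p,h_1(\theta))$ after a translation and the scaling (\ref{3.4}). This gives the assertions on $u$ and, in the original variables, the hypotheses of Lemma \ref{lem5.3} in $Q_{r/2}(z_0)$. That lemma gives the remaining assertions. \qed

\section{The singular set and the blow up limit}\label{sec6}

To apply Proposition \ref{prop5.1} we must control the pressure, which now contains a viscous part.

\begin{lemma}\label{lem6.1}
Let $(u,p,w)$ be admissible in $Q_r$. Then
\begin{eqnarray}
&&A(r/2)+E(r/2)\leq C(1+\Psi(r)),\label{6.1}\\
&&\Psi(s)\leq C\frac sr\Psi(r)+C\frac{r^2}{s^2}\Big(A(r/2)^{\frac12}E(r/2)+E(r/2)^{\frac34}\Big)\label{6.2}
\end{eqnarray}
for $0<s\leq r/2$. Moreover, there is $\lambda=\lambda(\Lambda)\in(0,\frac12)$ such that
\begin{equation}\label{6.3}
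P(\lambda r)\leq\tfrac1{16}P(r)+C\big(U(r)^{\frac12}+U(r)\big).
\end{equation}
\end{lemma}

\begin{proof}
We may take $r=1$. Lemma \ref{lem3.1} with $b=0$ and $c=0$ gives
\begin{equation}\label{6.4}
A(\tfrac12)+E(\tfrac12)\leq C\big(U(1)^{\frac23}+U(1)+U(1)^{\frac13}P(1)^{\frac23}\big),
\end{equation}
which implies (\ref{6.1}).

Let $\tilde u=u-[u]_{1/2}$. By interpolation and the Sobolev--Poincar\'e inequality, $\int|\tilde u|^3\leq C\|u\|_2\|\nabla u\|_2^2$ on $B_{1/2}$. Hence
$$
\int_{Q_{1/2}}|\tilde u|^3\leq CA(\tfrac12)^{\frac12}E(\tfrac12),\qquad\int_{Q_{1/2}}|S|^{\frac32}\leq CE(\tfrac12)^{\frac34}.
$$
Writing $u=\tilde u+[u]_{1/2}$, we find $U(s)\leq CsU(1)+Cs^{-2}\int_{Q_{1/2}}|\tilde u|^3$. Since $\Delta p=\dv\dv(S-\tilde u\otimes\tilde u)$, estimate (\ref{2.2}) gives
\begin{equation}\label{6.5}
P(s)\leq CsP(1)+Cs^{-2}\Big(\int_{Q_{1/2}}|\tilde u|^3+E(\tfrac12)^{\frac34}\Big).
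\end{equation}
These estimates prove (\ref{6.2}).

To prove (\ref{6.3}), take $s=\lambda$ in (\ref{6.5}) with $C\lambda\leq\frac1{32}$, and use $\int_{Q_{1/2}}|\tilde u|^3\leq CU(1)$. By (\ref{6.4}) and Young's inequality,
$$
C\lambda^{-2}E(\tfrac12)^{\frac34}\leq\tfrac1{32}P(1)+C\big(U(1)^{\frac12}+U(1)\big).
$$
This completes the proof.
\end{proof}

\textbf{Proof of Theorem \ref{thm1.1}.} We proceed in three steps.

\textbf{Step 1. Condition (i).} If $\Psi(z_0,r)<\varepsilon_0$, then the same inequality holds with the centre $z_h=(x_0,t_0+h)$ for small $h>0$. The point $z_0$ lies in the open cylinder $Q_{r/2}(z_h)$, so it is regular by Proposition \ref{prop5.1}.

\textbf{Step 2. Condition (ii).} Suppose that $E(r)\leq\varepsilon_*\leq1$ for all small $r$. By (\ref{6.1}) and (\ref{6.2}), for $0<\tau\leq\frac12$,
$$
\Psi(\tau r)\leq C\tau\Psi(r)+C\tau^{-2}\varepsilon_*^{\frac34}(1+\Psi(r)).
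$$
Fix $\tau$ with $C\tau\leq\frac14$. If $\varepsilon_*$ is small enough, then
$$
\Psi(\tau r)\leq\tfrac12\Psi(r)+\tfrac14\varepsilon_0.
$$
By iteration, $\Psi(\tau^jr)<\varepsilon_0$ for large $j$, and Step 1 applies.

\textbf{Step 3. The size of $\Sigma$.} We use the covering argument of \cite{CKN}. Let $\Sigma'\subseteq\Sigma$ be compact, and let $G$ be an open set containing $\Sigma'$ and compactly contained in $\cO$. By Step 2, each $z\in\Sigma'$ is the centre of arbitrarily small parabolic balls $D\subseteq G$ whose radius $r$ satisfies
$$
\varepsilon_*r\leq2\int_D|\nabla u|^2dxdt.
$$
Vitali's covering lemma gives $\mathcal P^1(\Sigma')\leq C\int_G|\nabla u|^2$. In particular $\Sigma'$ has Lebesgue measure zero, so $G$ can be chosen to make this integral arbitrarily small. Hence $\mathcal P^1(\Sigma)=0$. Finally, (\ref{1.2}) holds in $\cO\setminus\Sigma$ by Lemma \ref{lem5.3}. \qed

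\medskip
\textbf{Proof of Theorem \ref{thm1.2}.} We may take $z_0=0$. The proof has three steps.

\textbf{Step 1. The blow up limit.} Assume the hypotheses of (i). Iterating (\ref{6.3}) shows that $P(r)\leq M'$ for some $M'$ and all small $r$. By (\ref{6.1}), $A(r)$ and $E(r)$ are bounded as well. Let $(u_k,p_k,w_k)$ be the rescaling (\ref{3.4}) of $(u,p,h_1(\theta))$ by $r_k$. By (\ref{1.1}), Lemma \ref{lem2.1} and (\ref{2.1}), a subsequence satisfies, for every $R$,
\begin{eqnarray*}
&&u_k\rightarrow\bar u\ \mbox{ in }L^3(Q_R),\qquad\nabla u_k\rightharpoonup\nabla\bar u\ \mbox{ in }L^2(Q_R),\\
&&p_k\rightharpoonup\bar p\ \mbox{ in }L^{\frac32}(Q_R),
\end{eqnarray*}
and $\bar u\in L^\infty_tL^2_x(Q_R)$.

For each $\delta'\in(0,\frac14)$, the scale $2Rr_k$ is $\delta'$-good for large $k$, by Proposition \ref{prop4.1} (ii). Hence $w_k\rightarrow\lim_{r\rightarrow0}m(r)$ in measure on $Q_R$, and so $\tilde\mu(w_k)\rightarrow\bar\mu:=\mu(\theta_*)$ boundedly in measure. We can now pass to the limit in (\ref{1.1}) and, by lower semicontinuity of the dissipation, in (\ref{3.2}). For a constant viscosity and a divergence free field,
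$$
\dv(S\bar u)-S:\nabla\bar u=\bar\mu\Big(\Delta\frac{|\bar u|^2}{2}-|\nabla\bar u|^2\Big).
$$
Thus the limit of (\ref{3.2}) is the usual local energy inequality, and $(\bar u,\bar p)$ is a suitable weak solution with viscosity $\bar\mu$.

\textbf{Step 2. The limit is singular.} Suppose that $\bar u$ is bounded in some $Q_R$, and let $\eta\in(0,1)$. Choose $r_*\leq R$ so that $r^{-2}\int_{Q_r}|\bar u|^3\leq\eta/2$ for all $r\leq r_*$, and choose $J$ with $16^{-J}M'\leq\eta$. By the strong convergence in $L^3$, for large $k$,
$$
U(\lambda^jr_*r_k)\leq\eta,\qquad0\leq j\leq J.
$$
Applying (\ref{6.3}) $J$ times gives $\Psi(\lambda^Jr_*r_k)\leq C\eta^{1/2}$. For small $\eta$ this makes the origin regular by Theorem \ref{thm1.1}, a contradiction. This proves (i).

\textbf{Step 3. Proof of (ii).} Let $q=3$. Then $U(r)$ is bounded for small $r$. If the origin were singular, part (i) would give a solution $\bar u$ that is unbounded in every $Q_R$. By the scale invariance of the norm, $\bar u\in L^\infty_tL^3_x(Q_1)$, and this contradicts Lemma \ref{lem2.5}.

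Let $q>3$. Then $2\leq s<\infty$, so $\eta(r)=\|u\|_{L^s_tL^q_x(Q_r)}\rightarrow0$ as $r\rightarrow0$. On $Q_1$ we have
$$
\int|u|^3\leq\|u\|_{L^2_tL^3_x}\|u\|^2_{L^4_tL^3_x}\leq C\|u\|_{L^s_tL^q_x}\|u\|^2_{L^4_tL^3_x}.
$$
Scaling, (\ref{2.1}) and (\ref{6.1}) give $U(r/2)\leq C\eta(r)(1+\Psi(r))$. We apply (\ref{6.3}) at the scale $r/2$, and use $P(r/2)\leq4P(r)$ and $U(\lambda r/2)\leq\lambda^{-2}U(r/2)$. For small $r$, this yields
$$
\Psi(\lambda r/2)\leq\tfrac14\Psi(r)+C\eta(r)^{\frac12}(1+\Psi(r)).
$$
By iteration, $\liminf_{r\rightarrow0}\Psi(r)=0$, and the origin is regular. \qed

\section{The global existence}\label{sec7}

We construct solutions by the retarded mollification of \cite{CKN}, applied here to the coefficients as well as to the drift. The estimates for the temperature are the standard ones for integrable sources, as in \cite{FM,LX}.

\medskip
\textbf{Proof of Theorem \ref{thm1.3}.} The proof has three steps.

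\textbf{Step 1. Approximate solutions.} Let $J_n$ be convolution with a smooth nonnegative kernel of unit mass supported in $\{|x|<\frac1n,\ \frac1n<t<\frac2n\}$. Extend $u$ by $0$ and $\theta$ by $\underline\theta$ to negative times, and set
$$
b_n=J_nu,\quad\mu_n=J_n[\mu(\theta)],\quad\kappa_n=J_n[\kappa(\theta)],\quad S_n=\mu_n(\nabla u+\nabla u^T).
$$
On $\mathbb T^3$ consider
\begin{eqnarray}
&&u_t+(b_n\cdot\nabla)u+\nabla p=\dv S_n,\qquad\dv u=0,\label{7.1}\\
&&\theta_t+b_n\cdot\nabla\theta=\dv(\kappa_n\nabla\theta)+S_n:\nabla u,\label{7.2}
\end{eqnarray}
with mollifications of $u_0$ and $\theta_0$ as initial data, and with $p$ of mean zero.

On each successive time interval of length $\frac1n$, the coefficients are smooth and are determined by the past. Also $\dv b_n=0$ and $\Lambda^{-1}\leq\mu_n,\kappa_n\leq\Lambda$. So (\ref{7.1}) is a linear problem, which has a smooth solution by the Galerkin method and $H^k$ energy estimates. Then (\ref{7.2}) is a linear parabolic equation with a smooth nonnegative source. We obtain a global smooth solution $(u_n,p_n,\theta_n)$, and $\theta_n\geq\underline\theta$ by the maximum principle. It satisfies
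\begin{eqnarray}
&&\partial_te_n+\dv\big(e_nb_n+p_nu_n-S_nu_n-\kappa_n\nabla\theta_n\big)=0,\label{7.3}\\
&&\partial_ts_n+\dv(s_nb_n-\kappa_n\nabla s_n)=\theta_n^{-1}S_n:\nabla u_n+\kappa_n|\nabla s_n|^2,\label{7.4}
\end{eqnarray}
where $e_n=\frac12|u_n|^2+\theta_n$ and $s_n=\log\theta_n$.

\textbf{Step 2. Uniform bounds.} Fix $T>0$. The following bounds hold on $\mathbb T^3\times(0,T)$ and are independent of $n$. The energy identity for (\ref{7.1}) bounds $u_n$ in $L^\infty_tL^2_x\cap L^2_tH^1_x$. Hence $u_n$ and $b_n$ are bounded in $L^{10/3}$. Since
$$
\Delta p_n=\dv\dv(S_n-u_n\otimes b_n),
$$
the pressure is bounded in $L^{5/3}$. By (\ref{7.3}), $\theta_n$ is bounded in $L^\infty_tL^1_x$.

Multiplying (\ref{7.2}) by $\theta_n^{\alpha-1}$, with $0<\alpha<1$, and integrating shows that $\nabla\theta_n^{\alpha/2}$ is bounded in $L^2$. As $\theta_n\geq\underline\theta$, so is $\nabla s_n$. Interpolation between $L^\infty_tL^1_x$ and $L^\alpha_tL^{3\alpha}_x$ bounds $\theta_n$ in $L^{\alpha+2/3}$ for $\alpha>\frac13$, and thus in $L^r$ for every $r<\frac53$. By H\"older's inequality,
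$$
\int|\nabla\theta_n|^q\leq\Big(\int\theta_n^{\alpha-2}|\nabla\theta_n|^2\Big)^{\frac q2}\Big(\int\theta_n^{\frac{(2-\alpha)q}{2-q}}\Big)^{1-\frac q2}.
$$
Taking $\alpha$ close to $1$, we see that $\nabla\theta_n$ is bounded in $L^q$ for every $1<q<\frac54$. Since $\frac35+\frac3{10}<1$, the flux $\theta_nb_n$ is bounded in $L^1$. Therefore $\partial_tu_n$ and $\partial_t\theta_n$ are bounded in $L^1_tH^{-3}_x$.

\textbf{Step 3. The limit $n\rightarrow\infty$.} By Lemma \ref{lem2.1} and a diagonal argument, a subsequence satisfies, for every $T$,
\begin{eqnarray*}
&&u_n\rightarrow u\ \mbox{ and }\ b_n\rightarrow u\quad\mbox{in }L^r,\ r<\tfrac{10}3,\\
&&\theta_n\rightarrow\theta\quad\mbox{in }L^r,\ r<\tfrac53,\qquad s_n\rightarrow\log\theta\quad\mbox{in }L^2.
\end{eqnarray*}
The gradients and the pressure converge weakly in the spaces of Step 2. The coefficients $\mu_n$ and $\kappa_n$ converge to $\mu(\theta)$ and $\kappa(\theta)$ boundedly in measure.

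Each product in (\ref{7.1}), in (\ref{7.3}) and on the left of (\ref{7.4}) contains at most one weakly convergent factor, and the exponents above make it converge weakly in $L^1$. This gives (\ref{1.1}) and (\ref{1.3}) with the stated initial values. The right side of (\ref{7.4}) is the sum of the squares of
$$
\Big(\frac{\mu_n}{2\theta_n}\Big)^{\frac12}(\nabla u_n+\nabla u_n^T)\qquad\mbox{and}\qquad\kappa_n^{\frac12}\nabla s_n.
$$
Both converge weakly in $L^2$ to the corresponding expressions in $(u,\theta)$, so lower semicontinuity gives (\ref{1.4}). Thus $(u,p,\theta)$ is a weak solution, and the last assertion follows from Theorem \ref{thm1.1}. \qed

\end{document}
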